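# On finitely presented groups that split measurably

Claude

*Autonomous unpublished manuscript*

**AMS Subject Classification:** 20F67, 37A20, 31C20

**Keywords:** harmonic Dirichlet functions, measure equivalence, treeable groups, relative hyperbolicity

**Abstract.** We prove a measurable form of Stallings' theorem on ends: a finitely presented group that carries an invariant random connected, locally finite graph with infinitely many ends, or that is measure equivalent to a free product of two infinite groups, is relatively hyperbolic. The same holds for every finitely presented almost treeable group with a non-constant harmonic Dirichlet function.

## 1 Introduction

Throughout, $\Gamma$ is an infinite finitely generated group with identity $o$, $G$ is a Cayley graph of $\Gamma$, and $\delta$ is the distance in $G$. A function $f:\Gamma\to\mathbb R$ is *Dirichlet* if its increments along the edges are square summable. There is a non-constant harmonic Dirichlet function on $G$ exactly when the first $\ell^2$-Betti number $\beta_1(\Gamma)$ is positive [BV].

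*Relatively hyperbolic* always means hyperbolic relative to a finite family of proper subgroups. The graph $G$ is *asymptotically tree-graded* with respect to a family $\mathcal P$ of subsets if, in every asymptotic cone, the limits of sequences from $\mathcal P$ have three properties: they are closed geodesic subsets, two different ones share at most one point, and every non-trivial simple geodesic triangle lies in one of them [DS]. We need a theorem of Druţu [Dr, Theorem 1.5]: *if $G$ is asymptotically tree-graded with respect to $\mathcal P$ and is not contained in a bounded neighborhood of a member of $\mathcal P$, then $\Gamma$ is relatively hyperbolic.* The family $\mathcal P$ need not have any symmetry.

A random structure on $\Gamma$ is *invariant* if its law is preserved by left translations. The edges of an invariant random graph on $\Gamma$ may join arbitrary pairs of points. We add independent random labels whenever choices have to be made. We often use the mass transport principle: under an invariant rule for sending mass between points, the expected amounts leaving and entering $o$ are equal [BLPS]. We call $x$ the *base* of $(x,i)\in\Gamma\times\mathbb N$. The *density* $\operatorname{dens}(S)$ of an invariant random set $S\subseteq\Gamma\times\mathbb N$ is the expected number of its elements based at $o$.

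Two groups are *measure equivalent* if they have free probability measure preserving actions whose orbit relations, restricted to suitable sets of positive measure, are isomorphic [Fu]. A group is *treeable* if it carries an invariant random spanning tree. By Hjorth's theorem these are the groups measure equivalent to a free group (see [G3]). We call $\Gamma$ *almost treeable* if for every $\eta>0$ there is an invariant random forest on $\Gamma$ in which the two ends of any given edge of $G$ lie in the same tree with probability at least $1-\eta$. Amenable, treeable and free-by-amenable groups are almost treeable.

Cheeger and Gromov [CG] showed that amenability rules out non-constant harmonic Dirichlet functions on a Cayley graph. Elek and Tardos [ET] showed by a dimension count that coarse homogeneity can replace the group action. It is natural to ask what geometry the existence of such functions forces. Osin [O2] proved that a finitely presented group with $\beta_1>0$ that virtually maps onto $\mathbb Z$ is acylindrically hyperbolic. Linton [L] proved that finitely generated mapping tori of free groups are hyperbolic relative to mapping tori of finitely generated free groups.

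The basic source of harmonic Dirichlet functions is the presence of infinitely many ends, either in the group or only measurably [AG]. In the first case Stallings' theorem [St] describes the group. The measurable versions of that theorem, such as those of Ghys [Gh] and Tserunyan [T], describe the orbit relation instead. The class of treeable groups is large and has been studied mostly through examples [G3, CGMT].

The aim of this note is to draw a geometric conclusion from a measurable splitting. Theorem 9 gives the three statements of the abstract. In particular, *every finitely presented group measure equivalent to $F_2$ is relatively hyperbolic*, with no integrability assumption on the coupling. One cannot expect an actual splitting: cocompact Fuchsian triangle groups are measure equivalent to $F_2$ and do not split at all. We do not decide here whether $\beta_1>0$ alone suffices for a finitely presented group.

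## 2 The result

We cut $G$ along a sparse random set of edges into tree-like chambers, and enlarge the cuts to a family $\mathcal P$ with respect to which $G$ is asymptotically tree-graded. A count of Dirichlet functions then shows that the members of $\mathcal P$ cannot always fill $G$. As in [CG] and [ET], the point of the count is that few constraints remove little dimension. We use this standard fact in the following form.

**Claim 1.** *Let $U\subseteq\Gamma\times\{1,\dots,m\}$, $S\subseteq\Gamma\times\mathbb N$ and finitely supported vectors $v_s\in\ell^2(U)$, $s\in S$, form an invariant random structure. If almost surely no non-zero vector is orthogonal to all the $v_s$, then $\operatorname{dens}(U)\le\operatorname{dens}(S)$.*

**Proof:** Let $S_j$ consist of those $s=(x,i)\in S$ for which $i\le j$, $\|v_s\|\le j$, and the support of $v_s$ is based within distance $j$ of $x$. The map $s\mapsto v_s$ defines a bounded operator $\ell^2(S_j)\to\ell^2(U)$. Let $V$ be the partial isometry in its polar decomposition, so that $P_j=VV^*$ projects onto the closure of its range. By mass transport,
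$$\mathbb E\sum_{t\text{ at }o}\langle P_jt,t\rangle=\mathbb E\sum_{t\text{ at }o}\ \sum_{s\in S_j}\langle Vs,t\rangle^2=\mathbb E\sum_{s\in S_j\text{ at }o}\|Vs\|^2\le\operatorname{dens}(S).$$
The projections $P_j$ increase to the identity. ∎

We next give a criterion for being asymptotically tree-graded. It is in the spirit of Bowditch's fine graphs [B], Osin's thin triangles [O1] and Sisto's projection systems [Si], and we include a proof.

Let $\mathcal P$ be an indexed family of non-empty subsets of $\Gamma$. Form $\hat G$ from $G$ by adding, for each $P\in\mathcal P$, a new vertex $P$ adjacent to all points of $P$. Consider the following conditions, where $h$ and $L$ are positive integers.

**(A)** Every vertex of a geodesic in $\hat G$ is within $\hat G$-distance $h$ of every path with the same ends.

**(B)** There are maps $r_P:\Gamma\to P$ such that $\delta(r_Px,x)\le L$ for $x\in P$, and $\delta(r_Px,r_Py)\le L$ whenever $x,y$ are adjacent in $G$ or lie in a common member $Q\ne P$ of $\mathcal P$.

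**Lemma 2.** *Assume (A) and (B). There is a constant $\nu$ with the following property. If $p$ is a path in $G$ of length at most $2^j$, then every point of $\Gamma$ on a $\hat G$-geodesic between the ends of $p$ is within $\delta$-distance $\nu j$ of $p$.*

**Proof:** By repeated bisection of $p$, it suffices to prove the following. Given a geodesic triangle in $\hat G$ with corners $x,y,u\in\Gamma$, every point $z\in\Gamma$ of $[x,y]$ is within $\delta$-distance $\nu$ of a point of $\Gamma$ on the other two sides. We may assume that $z$ is not on those sides.

Walk from $z$ towards $x$ for $h+1$ steps and then, using (A), go in at most $h$ steps to a vertex $w^-$ on the other two sides. If $x$ is reached earlier, stop at $w^-=x$. Do the same towards $y$ to obtain $w^+$. Together these form a walk $W$ from $w^-$ to $w^+$ of length at most $4h+2$. Since $[x,y]$ is a geodesic, $W$ visits $z$ once, and its portions before and after $z$ are disjoint.

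Now follow the side containing $w^-$ towards $u$ for $5h+3$ steps. The vertex reached is at distance more than $h$ from $W$. By (A) it is joined to the segment $[w^+,u]$ by a path $W'$ of length at most $h$, and $W'$ misses $W$. Return to $w^+$ along that segment. If $u$ is reached earlier, return from $u$ and omit $W'$.

We have obtained a closed walk of length at most $q=20h+10$ that visits $z$ once, between two different neighbors. It contains a simple cycle through $z$. This cycle must leave $W$ along an edge not in $W$. That edge is not in $W'$, so it lies on one of the other two sides, and it has an end in $\Gamma$.

Suppose that the cycle passes through $a,P,a'$ in succession, where $P\in\mathcal P$. The rest of the cycle joins $a$ to $a'$ and avoids the vertex $P$. Applying $r_P$ to it gives $\delta(a,a')\le L(q+2)$. So we can take $\nu=qL(q+2)$. ∎

**Lemma 3.** *If (A) and (B) hold, then $G$ is asymptotically tree-graded with respect to $\mathcal P$.*

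**Proof:** Fix an asymptotic cone with scaling sequence $(d_j)$. A non-empty limit set $A=\lim P_j$ is closed. By (B) the maps $r_{P_j}$ induce a Lipschitz retraction $r_A$ of the cone onto $A$, and $r_A$ is constant on every other limit set. In particular, two different limit sets share at most one point.

Let $x=\lim x_j$ and $y=\lim y_j$ be different points of a simple closed curve. We show that they lie in a common limit set. On a $\hat G$-geodesic from $x_j$ to $y_j$, let $z_j$ be the last point of $\Gamma$ with $\delta(x_j,z_j)\le\delta(x_j,y_j)/2$, and let $z_j'$ be the next point of $\Gamma$.

Take either arc of the curve from $x$ to $y$, and any $\eta>0$. There are paths in $G$ from $x_j$ to $y_j$, of length $O(d_j)$, whose limit lies within $\eta$ of the arc. By Lemma 2 they pass within $O(\log d_j)$ of $z_j$ and of $z'_j$. Hence $\lim z_j$ and $\lim z'_j$ exist and lie on both arcs. By their choice they equal $x$ and $y$, respectively. So $z_j$ and $z'_j$ are not adjacent for almost all $j$, and therefore lie in a common member of $\mathcal P$.

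Let $A$ be the limit set containing $x$ and $y$. If a point $w$ of the curve were outside $A$, then $\{x,w\}$ and $\{w,y\}$ would lie in limit sets other than $A$, giving $x=r_A(w)=y$. So the whole curve lies in $A$.

Finally, any limit set $A$ is arcwise connected, being a retract of the cone. If a geodesic between two points of $A$ left $A$, a segment of it and an arc in $A$ would form a simple closed curve with two points in $A$ but not contained in $A$. So $A$ is geodesic. ∎

We now describe the random input. A *tree system* is an invariant random structure consisting of:

- a partition of $\Gamma$ into *parts*, each inducing a connected subgraph of $G$;
- a set $U\subseteq\Gamma\times\{1,\dots,m\}$, where $m$ is a constant;
- for each part $B$, an oriented tree $T_B$ whose edges are the elements of $U$ based in $B$, and a map $\pi:B\to V(T_B)$ such that every edge based at $x$ starts at $\pi(x)$.

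The trees need not be locally finite. Write $t^-$ and $t^+$ for the initial and terminal vertices of $t\in U$. Let $\varepsilon$ be the expected number of neighbors of $o$ outside the part of $o$. With the convention $1/\infty=0$, put
$$b=\mathbb E\sum_{t\in U\text{ at }o}\Big(1-\frac1{\deg t^-}-\frac1{\deg t^+}\Big).$$

From now on $\Gamma$ is finitely presented. Choose $\ell$ so that every cycle of $G$ is a sum modulo 2 of cycles of length at most $\ell$, and call the latter *cells*. Fix a tree system and positive integers $k$, $D$ and $n$.

An edge $xy$ of $G$ is *good* if $x$ and $y$ lie in the same part and the tree path from $\pi(x)$ to $\pi(y)$ has length at most $k$. We then say that it *crosses* the edges of that path. The other edges are *bad*. The components of the spanning subgraph of good edges are the *chambers*.

Let $N$ be the union of the bad edges and of all cells containing a bad edge. The components of $N$ are the *walls*. Deleting the bad edges from $N$, but keeping all its vertices, leaves a graph whose components we call *rims*. Each rim lies in one chamber and one wall. Let $\mathcal B$ be the graph whose vertices are the chambers and the walls and whose edges are the rims. The next lemma is the usual separation argument for tracks [Du].

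**Lemma 4.** *The graph $\mathcal B$ is a tree.*

**Proof:** It is connected because $G$ is. Suppose that a rim $I$ lies on a cycle of $\mathcal B$. For a bad edge $e$ let $\alpha(e)$ be the number of its ends in $I$ modulo 2, and put $\alpha(e)=0$ for good edges. On $N$ the function $\alpha$ is the coboundary of the indicator of $I$. Every cell lies in $N$ or consists of good edges, so $\alpha$ sums to zero on all cells, and hence on all closed walks.

The cycle of $\mathcal B$ lifts to a closed walk in $G$ that runs alternately in chambers and in walls. It switches between the two exactly once at a vertex of $I$. So $\alpha$ sums to 1 on this walk, a contradiction. ∎

A good edge crosses at most $k$ elements of $U$. By mass transport, almost surely each $t\in U$ is crossed by finitely many good edges. Call $t$ a *gate* if the ends of all these edges are within distance $D$ of the base of $t$. A gate *belongs* to the chamber containing its base.

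For a chamber $C$ in a part $B$ we define a tree $T_C$. Take the smallest subtree of $T_B$ containing $\pi(C)$, and contract every edge that is not a gate belonging to $C$. Call the resulting vertices *nodes*. Then attach each $x\in C$ as a new leaf to the node containing $\pi(x)$, by an edge named $(x,0)$.

Every edge of $T_C$ has a base in $C$, and the edges based at $x$ all meet at one node. For a good edge $e=xy$ of $C$, let $p(e)$ be the path in $T_C$ between the leaves $x$ and $y$. The edges of $p(e)$ are based within distance $D$ of both $x$ and $y$.

We single out two kinds of subtrees of $T_C$, called *seeds*:

- for each node, its *star*, consisting of all edges at that node;
- for each rim $I$ in $C$, the union of the edges $(x,0)$ with $x\in I$ and the paths $p(e)$ with $e$ an edge of $I$.

An edge lies in at most $M$ seeds, where $M-2$ is the size of a ball of radius $D$ in $G$. A *link* is a pair of seeds together with a common edge, and it has the same base as that edge. A set of links generates an equivalence relation on the seeds. The union of the seeds in one *class* is a subtree of some $T_C$, which we call the tree of the class.

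Few links are needed to make the overlaps between classes uniformly bounded. The argument resembles the folding and minimization method of Arzhantseva and Ol'shanskii [AO].

**Lemma 5.** *There is an invariant random set of links, of density at most $M(m+1)/n$, such that the trees of any two different classes have fewer than $n$ common edges.*

**Proof:** We start with no links and proceed in rounds $1,2,\dots$. In a given round, call a set of $n$ edges *critical* if it lies in the trees of two different current classes. Select a maximal family of pairwise disjoint critical sets.

This can be done invariantly. Treat the countably many $\Gamma$-orbits of $n$-subsets of $\Gamma\times\{0,\dots,m\}$ one after another, each greedily in the order of independent uniform labels. Within an orbit a set meets boundedly many others, so almost surely the greedy choice is well defined.

For each selected set, choose at random one of its edges and two classes whose trees contain the set. Link two seeds through that edge, one from each class, again chosen at random.

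Whenever an edge lies in a selected set, the number of classes whose trees contain it decreases. So each edge lies in at most $M$ selected sets over all rounds. Let each link send mass $1/n$ to every edge of its set. An edge receives at most $M/n$, which gives the bound on the density.

Suppose that the trees of two final classes share a set of $n$ edges. This set is critical in all sufficiently late rounds. By maximality it meets a selected set in each of these rounds, which is impossible. ∎

Fix such a set of links. Consider the graph whose vertices are the classes and the walls, in which each rim joins its wall to the class of its seed. We call its components *pieces*. This graph maps to $\mathcal B$, bijectively on edges. By Lemma 4, each piece $P$ maps isomorphically onto a subtree $\mathcal B_P$ of $\mathcal B$. In particular $P$ has at most one class in any chamber. For $P\ne Q$, the trees $\mathcal B_P$ and $\mathcal B_Q$ are disjoint or meet in a single chamber.

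We also regard $P$ as a subset of $\Gamma$, namely the set of bases of the edges in the trees of its classes. This subset contains all vertices of the walls of $P$. Let $\mathcal P$ be the family of pieces.

The next two lemmas concern a single sample, so the choices in them need not be invariant. Fix a vertex $x_I$ in each rim $I$.

**Lemma 6.** *The family $\mathcal P$ satisfies (B).*

**Proof:** We first work in one chamber $C$, with a class whose tree is $\tau$. Call a node *foreign* if its star is not a seed of this class. We claim that the bases of the edges of $\tau$ at a foreign node $v$ form a set of diameter at most $2Dn$.

There are fewer than $n$ such edges by Lemma 5. Split them into two non-empty sets $E_1$ and $E_2$. This divides all edges of $\tau$ into two sides, according to their direction from $v$. Linked seeds share an edge, so some seed of the class has edges on both sides. The star of a node other than $v$ lies on one side, so this seed comes from a rim. The paths of adjacent edges of the rim share a leaf edge. Hence some $p(e)$ has edges on both sides, and so contains an edge of $E_1$ and an edge of $E_2$. Their bases are at distance at most $2D$. Since the splitting was arbitrary, the claim follows.

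For an edge $s$ of $\tau$, let $r(s)$ be its base. For any other edge $s$ of $T_C$, the vertex $v$ of $\tau$ nearest to $s$ is a foreign node. Let $r(s)$ be the base of an edge of $\tau$ at $v$, chosen once for each $v$.

If a subtree $\sigma$ of $T_C$ has no edge in common with $\tau$, then $r$ is constant on $\sigma$. Otherwise the claim shows that $r(\sigma)$ lies within distance $2Dn$ of the bases of the edges of $\sigma\cap\tau$. Put $L_0=6Dn^2$. Then $r(\sigma)$ has diameter at most $L_0$ in the following two cases.

1. The bases of the edges of $\sigma$ have diameter at most $2D$. This covers $\sigma=p(e)$, and also the subtree formed by the edges with a given base.
2. The subtree $\sigma$ is the tree of another class. Here $\sigma\cap\tau$ has fewer than $n$ edges. Two adjacent ones meet at a node that is foreign to at least one of the two classes. So the bases of $\sigma\cap\tau$ have diameter at most $2Dn^2$.

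For $x\in C$ put $r_\tau(x)=r((x,0))$. By case 1, $r_\tau$ changes by at most $L_0$ along a good edge, and it moves the bases of $\tau$ by at most $L_0$. By both cases, it maps the bases of the tree of any other class to a set of diameter at most $3L_0$.

Now let $P$ be a piece. On a chamber of $\mathcal B_P$ put $r_P=r_\tau$, where $\tau$ is the tree of the class of $P$ in that chamber. For any other chamber $C'$, the path in $\mathcal B$ from $C'$ to $\mathcal B_P$ arrives at a chamber through some rim $I$. Put $r_P=r_P(x_I)$ on all of $C'$.

Let $Q\ne P$. If $\mathcal B_Q$ misses $\mathcal B_P$, then $r_P$ is constant on $Q$. If they meet in the chamber $C$, then $r_P(Q)=r_P(Q\cap C)$, which has diameter at most $3L_0$. Finally, the two ends of a bad edge lie in one wall. They are fixed by $r_P$ if this wall belongs to $P$, and otherwise they lie in a common piece $Q\ne P$. So (B) holds with $L=3L_0$. ∎

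**Lemma 7.** *The family $\mathcal P$ satisfies (A).*

**Proof:** In $\mathcal B$ replace each chamber $C$ by the tree $T_C$, attaching the edge $I$ at the leaf $x_I$. The result is a tree $\mathcal T$. We assign a subtree $\sigma(z)$ of $\mathcal T$ to every vertex $z$ of $\hat G$.

For a piece $P$, let $\sigma(P)$ consist of the trees of its classes, its walls, and the edges joining them. For $x\in\Gamma$, let $\sigma(x)$ consist of the edges based at $x$ and the paths $p(e)$ of the good edges at $x$. If $x$ lies in a wall of the piece $P$, add $\sigma(P)$ to $\sigma(x)$. Adjacent vertices of $\hat G$ then have intersecting subtrees.

Conversely, let $v$ be a vertex of $\mathcal T$. If $v$ is a wall, let $P_v$ be its piece. If $v$ is a node or a leaf attached to a node, let $P_v$ be the piece containing the star of that node. If $v\in\sigma(P)$, then $P=P_v$ or the two pieces share the base of an edge at $v$. If $v\in\sigma(x)$, then $x$ lies in such a piece $P$ or is within distance $D$ of the set $P_v$. So every $z$ with $v\in\sigma(z)$ is within $\hat G$-distance $D+2$ of $P_v$. Hence vertices with intersecting subtrees are at distance at most $\Delta=2D+4$.

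Let $z_i$ be a vertex of a geodesic $z_0,\dots,z_q$, and let $p$ be a path from $z_0$ to $z_q$. The three subtrees
$$\bigcup_{j\le i}\sigma(z_j),\qquad \bigcup_{j\ge i}\sigma(z_j),\qquad \bigcup_{w\in p}\sigma(w)$$
intersect pairwise, so they have a common vertex. Thus there are $j\le i\le j'$ and $w\in p$ such that $z_j$, $z_{j'}$ and $w$ are pairwise within distance $\Delta$. It follows that $z_i$ is within $2\Delta$ of $w$. ∎

**Theorem 8.** *Let $\Gamma$ be finitely presented. There is a constant $c$, depending only on $G$, such that if some tree system satisfies $b>c\,\varepsilon$, then $\Gamma$ is relatively hyperbolic.*

**Proof:** Let $c$ be the number of edges in a ball of radius $\ell$. We assume that $\Gamma$ is not relatively hyperbolic and prove $b\le c\,\varepsilon$. By Lemmas 3, 6 and 7 and Druţu's theorem, almost surely $\Gamma$ lies in a bounded neighborhood of some piece $P$.

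Let $U'$ be the set of gates and let $a\in\ell^2(U')$. For each chamber $C$ in a part $B$, choose a function $F_C$ on $V(T_B)$ with $F_C(t^+)-F_C(t^-)=a(t)$ for the gates $t$ belonging to $C$, and with increment zero on all other edges. It induces a function on $V(T_C)$, with the value $f(x)=F_C(\pi(x))$ at the leaf $x$. The *anchors* of a seed are its center if it is a star, and the vertices of its rim otherwise.

Divide the pairs $(t,\pm)$ with $t\in U'$ into *bunches*. Two pairs are in the same bunch if their gates belong to the same chamber and they name the same vertex $t^\pm$ of $T_B$. We impose three kinds of conditions on $a$.

1. For each edge $xy$ of a rim, $f(x)=f(y)$.
2. For each link in $T_C$, the function $F_C$ has the same value at an anchor of one seed as at an anchor of the other. For a rim we use a random vertex among those nearest to the base of the link.
3. For each finite bunch $J$, $\sum_{(t,\pm)\in J}\pm a(t)=0$.

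Each condition says that $a$ is orthogonal to a finitely supported vector. We show that together they force $a=0$.

By the first condition $f$ is constant on each rim. By Lemma 4 we can adjust the additive constants of the $F_C$ so that $f$ is constant on each wall. Then $f$ has increment zero on bad edges, and by the second condition all anchors in the piece $P$ carry the same value. We may assume that this value is 0.

Let $\alpha(x)$ be the sum of $|a(t)|$ over the gates based within distance $2D$ of $x$. Clearly $\alpha\in\ell^2(\Gamma)$. For a good edge $xy$ we have $|f(x)-f(y)|\le\alpha(x)$, so $f$ is a Dirichlet function.

A point $x\in P$ is the base of an edge in a seed of $P$. Thus the leaf $x$ is joined to an anchor using only edges based at $x$ and edges of a single path $p(e)$ containing one of them. This gives $|f(x)|\le\alpha(x)$ on $P$. Choose a map $\psi:\Gamma\to P$ that moves points a bounded distance. Its fibers have bounded size, so $f\circ\psi\in\ell^2(\Gamma)$. Also $f-f\circ\psi\in\ell^2(\Gamma)$ because $f$ is Dirichlet [ET, Lemma 6]. Hence $f\in\ell^2(\Gamma)$.

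For a gate $t$ with base $x\in C$, put $\varphi(t,\pm)=F_C(t^\pm)$. These two values are $f(x)$ and $f(x)+a(t)$, so $\varphi$ is square summable. It has a constant value $\varphi_J$ on each bunch $J$, and this value is zero if $J$ is infinite. By the third condition,
$$\|a\|^2=\sum_{t\in U'}a(t)\big(\varphi(t,+)-\varphi(t,-)\big)=\sum_{J\text{ finite}}\varphi_J\sum_{(t,\pm)\in J}\pm a(t)=0 .$$

It remains to count the conditions. Let $\varepsilon_k$ be the expected number of bad edges at $o$. Every rim edge lies within distance $\ell$ of an end of a bad edge, so the conditions of the first kind have density at most $c\,\varepsilon_k$. Here each is based at a random end of its edge. Likewise base each finite bunch at the base of a random member. Writing $J(t,\pm)$ for the bunch of $(t,\pm)$, Claim 1 and Lemma 5 give
$$\mathbb E\sum_{t\in U'\text{ at }o}\Big(1-\frac1{|J(t,-)|}-\frac1{|J(t,+)|}\Big)\le c\,\varepsilon_k+\frac{M(m+1)}n .$$

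Let $n\to\infty$, then $D\to\infty$, then $k\to\infty$. For fixed $k$, every element of $U$ is a gate once $D$ is large. Since parts are connected, any two points of a part lie in one chamber once $k$ is large. So $|J(t,\pm)|$ tends to $\deg t^\pm$, and $\varepsilon_k$ tends to $\varepsilon$. Bounded convergence gives $b\le c\,\varepsilon$. ∎

**Theorem 9.** *A finitely presented group $\Gamma$ is relatively hyperbolic in each of the following cases.*

*(i) It carries an invariant random connected, locally finite graph with more than two ends.*

*(ii) It is measure equivalent to a free product of two infinite groups.*

*(iii) It is almost treeable and its Cayley graph has a non-constant harmonic Dirichlet function.*

**Proof:** We construct tree systems to which Theorem 8 applies. In the first two cases there is a single part, so $\varepsilon=0$ and we only need $b>0$.

(i) Let $Y$ be the random graph. We use trifurcations, as Burton and Keane [BK] do. There are finite sets $o\in F\subseteq F'\subseteq\Gamma$ and an integer $m$ such that the following event has positive probability: $F$ is connected in $Y$, all its $Y$-neighbors lie in $F'$, and $Y\setminus F$ has between 3 and $m$ infinite components. Select $g\in\Gamma$ if the $g$-translate of this event occurs and $g$ has the smallest random label among all $g'$ with $g'F'\cap gF'\ne\emptyset$. The selected sets $gF$ are disjoint and non-adjacent in $Y$.

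For each selected $g$, number the infinite components $A$ of $Y\setminus gF$ at random. These give the elements $(g,i)$ of $U$, and each gives a bipartition $\{A,\Gamma\setminus A\}$. Let $\pi(x)$ be the set of points that no bipartition separates from $x$.

An edge of $Y$ crosses at most one bipartition. Each $gF$ lies in one set $\pi(g)$, and all edges from $gF$ into $A$ end in one further set of this kind. Let $(g,i)$ join these two sets. The resulting graph is connected and all its edges are bridges, so it is a tree.

We have $\deg t^-\ge3$. If $\deg t^+=1$, then $t^+$ is the whole infinite set $A$, and its points could each send unit mass to the base of $t$. Mass transport excludes this. So $b\ge\operatorname{dens}(U)/6>0$.

(ii) Let $\Gamma$ act freely on a probability space $\Omega$, preserving the measure, and let the orbit relation on a set $\Omega_0$ of positive measure be isomorphic to a restriction of the orbit relation of such an action of $\Lambda_1*\Lambda_2$. We may assume that $\Omega_0$ meets every orbit. For random $\omega\in\Omega$ put $U=\{x\in\Gamma: x^{-1}\omega\in\Omega_0\}$, with $m=1$.

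The isomorphism identifies $U$ with a subset of an orbit of $\Lambda_1*\Lambda_2$. That orbit is the edge set of a tree, in which each point runs from its $\Lambda_1$-orbit to its $\Lambda_2$-orbit. Contract the edges outside $U$. By Poincaré recurrence all remaining degrees are infinite. Let $\pi(x)$ be the initial vertex of the edge $xg$, where $g$ is the first element with $xg\in U$ in a fixed enumeration of $\Gamma$ starting with $o$. Then $b=\operatorname{dens}(U)>0$.

(iii) We use two theorems of Gaboriau. A subrelation of a treeable equivalence relation is treeable [G1]. An invariant random connected graph on $\Gamma$ has expected degree at least $2+2\beta_1(\Gamma)$ [G2].

Take a forest as in the definition of almost treeability. Let the parts be the components formed by those edges of $G$ that have both ends in one tree. We can make $\varepsilon$ as small as we wish. By the first theorem the parts carry invariant random spanning trees. Orient their edges at random and base each edge at its initial point. Together with the edges of $G$ between different parts, these trees form a connected graph. By the second theorem, the tree edges have density at least $1+\beta_1(\Gamma)-\varepsilon/2$.

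Let $U$ consist of the tree edges $xy$ with $\delta(x,y)\le R$, where $R$ is so large that $\operatorname{dens}(U)\ge1+(\beta_1(\Gamma)-\varepsilon)/2$. Contract the other tree edges, and let $\pi$ be the quotient map. Let each $t\in U$ send the masses $1/\deg t^\pm$ to its respective ends in $\Gamma$. Every point receives at most 1, so
$$b\ge\operatorname{dens}(U)-1\ge\frac{\beta_1(\Gamma)-\varepsilon}{2}.$$
Since $\beta_1(\Gamma)>0$, this exceeds $c\,\varepsilon$ when $\varepsilon$ is small. ∎

**Corollary 10.** *Every finitely presented non-amenable treeable group, and every finitely presented free-by-amenable group with $\beta_1>0$, is relatively hyperbolic. In particular these groups are SQ-universal and contain non-abelian free subgroups.*

**Proof:** A non-amenable treeable group is measure equivalent to a non-abelian free group, so case (ii) applies.

Let $H$ be a free normal subgroup of $\Gamma$ with amenable quotient. Then $\Gamma/H$ has invariant random partitions into finite sets that separate neighbors with arbitrarily small probability [BLPS]. From each finite set choose one coset at random, and put on it the Cayley tree of a basis of $H$. Join every point $x$ of the other cosets in that set to $xg$, where $g$ is the first element of $\Gamma$ that takes $x$ into the chosen coset. So $\Gamma$ is almost treeable and case (iii) applies.

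None of these groups is virtually cyclic, so the last statement follows from [AMO]. ∎
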